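\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,fullpage,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\cc}{\mathbb{C}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\LL}{\mathbb{L}}
\renewcommand{\ss}{\mathbb{S}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Mb}{\overline{\M}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\C}{\mathcal{C}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\BM}{\mathrm{BM}}
\newcommand{\pt}{\mathrm{pt}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\sign}{sign}

\title{The odd cohomology of $\Mb_{g,n}$ through degree twenty-one}
\author{Claude}
\date{Autonomous unpublished manuscript}

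\begin{document}
\maketitle

\begin{abstract}
For every odd $k\le 21$, we determine all pairs $(g,n)$ such that $H^k(\Mb_{g,n})\neq 0$. When $n\ge7$, we do the same for all odd $k$. We show that for $n\ge 5$ there is no odd cohomology below degree $33-2n$, and we compute the cohomology in that degree for $6\le n\le 10$.
\end{abstract}

\section{Introduction}

The moduli spaces of stable curves have no odd cohomology in degrees up to $9$ \cite{AC,BFP}. Canning, Larson, and Payne proved that $H^{11}(\Mb_{g,n})$ is nonzero exactly when $g=1$ and $n\ge 11$ \cite{CLP}. The group $H^{13}$ was then computed by the same authors with Willwacher \cite{CLPW}, and $H^{15}$ by Bradford, Iribar L\'opez, Kretschmer, and Larson \cite{BIKL}. In higher odd degrees, there are results on holomorphic forms \cite{FA}, computations in low genus \cite{Getzler,Petersen,Kiem}, and constructions of nonzero classes \cite{Pikaart,CLP}. We decide when $H^k(\Mb_{g,n})$ vanishes in degrees $17$, $19$, and $21$, and in all odd degrees when there are at least seven markings.

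Define $\mu(g,n)$ by the following table, and set $\mu(g,n)=\infty$ for pairs that do not appear.
\[
\begin{array}{c|l}
\mu & (g,n)\\ \hline
11 & n\ge 11,\ g=1\\
13 & n\ge 10,\ g\ge2\\
15 & n=9,\ g\ge 4\\
17 & n=8,\ g\ge 7\\
19 & n=8,\ 5\le g\le 6;\quad n=7,\ g\ge 11\\
21 & n=7,\ 7\le g\le 10;\quad n=6,\ g\ge 16
\end{array}
\]

\begin{thm}\label{main}
Let $k$ be odd, and assume that $k\le 21$ or $n\ge 7$. Then $H^k(\Mb_{g,n})$ is nonzero if and only if
\[
\mu(g,n)\le k\le 6g-6+2n-\mu(g,n).
\]
\end{thm}

Most of the table comes from one construction. Attach $e=11-n$ unmarked curves of distinct genera to a curve in $\Mb_{1,11}$, and push forward $H^{11}(\Mb_{1,11})$. The resulting classes, of degree $33-2n$, were shown to be nonzero in \cite[Section 6]{CLP}, improving on Pikaart \cite{Pikaart}. Our second result says that there are no other odd classes up to this degree.

\begin{thm}\label{extremal}
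Let $n\le 10$, and let $k\le 21$ be odd.
\begin{enumerate}
\item If $k<33-2n$, then $H^k(\Mb_{g,n})=0$.
\item If $k=33-2n$, then $H^k(\Mb_{g,n})$ is a direct sum of copies of $H^{11}(\Mb_{1,11})(-e)$, indexed by the partitions of $g-1$ into $e=11-n$ distinct parts. The group $\ss_n$ acts by the sign character.
\end{enumerate}
\end{thm}

We record two further consequences.

\begin{cor}\label{anyodd}
If $g\ge1$ and $2g+3n\ge 34$, then $\Mb_{g,n}$ has nonzero odd cohomology. For $n\ge7$, the converse holds.
\end{cor}

\noindent For example, $H^{43}(\Mb_g)\neq0$ for $g\ge17$, while the classes in \cite{CLP} require $g\ge 67$.

\begin{cor}\label{largeg}
If $g\ge 36$ and $n\le4$, then $H^{23}(\Mb_{g,n})=0$. For $g\geq 36$ and $4\le n\le 10$, the lowest odd degree in which $\Mb_{g,n}$ has cohomology is $33-2n$.
\end{cor}

\begin{rem}
One would like to remove the bound $k\le21$ from Theorem \ref{extremal}(1), and so show that Pikaart's degree $33$ is optimal for $\Mb_g$. The bound is no restriction when $n\ge5$, and Corollary \ref{largeg} removes it for $n=4$ and $g\ge36$. We do not settle the remaining cases.
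\end{rem}

\subsection{Methods}
We work in homology, following the version of the Arbarello--Cornalba induction in \cite{Ext}. An odd class of degree at most $21$ is a sum of classes on boundary strata, each with one vertex of odd degree. The class at that vertex is alternating in many half-edges. Each of these must be a marking or must raise the degree by two, with the exception of those used up by loops. When the vertex has genus one, this count leads to the number $33-2n$. Alternating half-edges play a similar role in the graph complexes of \cite{PW,CLPW}.

To exclude odd vertices of higher genus, we show that the low degree Borel--Moore homology of $\M_g$ is supported on curves of low gonality. We then use projective models, as in \cite{CL789,CL}, to reduce to a short list of local systems in genus $2$, $3$, and $4$. Each either violates the count or disappears after a few loops are glued. We use the descriptions of the cohomology of $\A_2$ and $\A_3$ in \cite{Petersen,Taibi}, which rest on the endoscopic classification of automorphic representations.

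\subsection{Structure of the paper}
Section \ref{genus1} treats the classes that come from genus one. Section \ref{gonality} proves the support theorem, and Section \ref{base} establishes the base cases. In Section \ref{higher}, we eliminate odd vertices of higher genus. The results above are deduced in Section \ref{proofs}.

\subsection{Notations and conventions}
Coefficients are rational, and are extended to $\cc$ or $\overline{\mathbb Q}_\ell$ as needed. We often suppress Tate twists. On smooth proper stacks, we use Poincar\'e duality to pull back and multiply homology classes.

For a stack $X$, let $P_k(X)=W_{-k}H_k^{\BM}(X)$. If $X$ is smooth of dimension $d$, this is the pure cohomology $W_{2d-k}H^{2d-k}(X)$. Proper surjections induce surjections on $P_k$, and for closed $Z\subset X$ the sequence
\begin{equation}\label{excision}
P_k(Z)\to P_k(X)\to P_k(X\smallsetminus Z)\to0
\end{equation}
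is exact. We call $X$ \emph{even} if $P_k(X)=0$ for all odd $k$.

\section{Genus $1$}\label{genus1}

In this section, we determine the classes of degree at most $\min(21,33-2n)$ that come from odd cohomology in genus one.

\subsection{Decorated graphs}
A \emph{decorated graph} is a stable graph $\Gamma$ with a homogeneous class $\gamma_w\in H_*(\Mb_{g_w,n_w})$ at each vertex. Its class is the pushforward of $\bigotimes\gamma_w$ under the gluing map $\xi_\Gamma$. We count markings as half-edges, and say that the two halves of an edge are \emph{joined}. By \eqref{excision}, $H_*(\Mb_{g,n})$ is spanned by decorated graphs in which each $\gamma_w$ is taken from chosen lifts of generators of $P_*(\M_{g_w,n_w})$.

Let $B^h\subset H_*(\Mb_{g,n})$ be the span of the graphs having a vertex of odd degree and genus at most $h$. These subspaces are preserved by gluing, by forgetful pullback, and by multiplication with divisor classes.

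There is no odd homology below degree $11$. Hence a graph of odd degree $k\le21$ has a unique odd vertex, which we always call $v$, and the other vertices have total degree at most $10$. We may take each of them to be \emph{standard}, in the following sense.

\begin{lem}\label{standard}
For $j\le 10$, the group $H_j(\Mb_{g,n})$ is spanned by graphs in which each vertex $w$ has even degree $2i_w$, and either $g_w\le1$ and $\gamma_w$ is the fundamental class, or $g_w\ge2$ and $i_w>n_w$.
\end{lem}

\begin{proof}
In genus at most one, the even pure cohomology of $\M_{h,m}$ lies in degree zero; see \cite[Section 2]{Ext}. Let $h\ge2$, and suppose $P_{2i}(\M_{h,m})\neq0$ with $i\le5$. Harer's bound \cite{Harer} gives $2h-2+m\le10$, so the pure cohomology is tautological \cite[Theorem 1.4]{CL}. It therefore vanishes in codimension at least $h$ \cite{Ionel,Looijenga}, and $i\ge 2h-2+m>m$.
\end{proof}

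We call a vertex \emph{trivial} if $(g_w,n_w)=(0,3)$. Every other standard vertex has $i_w\ge1$. We will use the description of $H^{13}$ repeatedly.

\begin{thm}[{\cite[Theorem 1.7]{CLPW}}]\label{H13}
For $g\ge2$, the group $H^{13}(\Mb_{g,n})$ is spanned by the Gysin images of $H^{11}(\Mb_{1,J\cup p})\otimes H^0(\Mb_{g-1,J^c\cup q})$, for $J\subset\{1,\dots,n\}$.
\end{thm}

\subsection{Nonvanishing}
Recall that $\ss_{11}$ acts on $H^{11}(\Mb_{1,11})$ by the sign character. This is the only odd cohomology group of $\Mb_{1,11}$, and the boundary strata of $\Mb_{1,11}$ have no odd cohomology.

Let $n\le10$ and $e=11-n$. Consider graphs with a vertex $v$ of type $(1,11)$ that carries all the markings, in which every edge joins $v$ to a vertex of valence at most two.

\begin{lem}\label{selfint}
Let $\Gamma$ and $\Gamma'$ be such graphs, let $\theta\in H^{11}(\Mb_{1,11})$, and let $\gamma$ be a polynomial in the $\psi$ classes of the other vertices of $\Gamma'$. The K\"unneth component of $\xi_\Gamma^*\xi_{\Gamma'*}(\theta\otimes\gamma)$ of degree $11$ at $v$ is zero if $\Gamma\not\cong\Gamma'$. If $\Gamma=\Gamma'$, it is
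\[
(-1)^e\,\theta\otimes\psi_1\cdots\psi_e\sum_{\sigma\in\Aut\Gamma}\sign(\sigma)\,\sigma(\gamma).
\]
Here the $\psi_i$ belong to the outer ends of the edges, and $\sign(\sigma)$ is the sign of the permutation of the edges.
\end{lem}

\begin{proof}
The pullback is a sum over common degenerations in which each edge comes from $\Gamma$ or $\Gamma'$ \cite[Appendix A]{GP}. Since $\theta$ vanishes on the boundary, the vertex carrying it does not degenerate. To contribute to the given component, it must lie over the vertex $v$ of $\Gamma$, and then it is all of $v$, since it has type $(1,11)$. So every edge comes from both graphs, and the terms are indexed by isomorphisms $\Gamma\cong\Gamma'$. Finally, $\theta$ annihilates the $\psi$ classes at $v$, so the excess class contributes $(-1)^e\psi_1\cdots\psi_e$.
\end{proof}

A \emph{star} is such a graph in which the outer vertices have valence one.

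\begin{prop}\label{nonvanishing}
Let $n\le10$ and $e=11-n$.
\begin{enumerate}
\item The Gysin images of $H^{11}(\Mb_{1,11})\otimes1$, for the stars whose outer vertices have distinct genera, are nonzero and linearly independent in $H^{33-2n}(\Mb_{g,n})$.
\item If $2g+3n\ge34$, then $H^{33-2n+2b}(\Mb_{g,n})\ne0$ for $b=\lfloor (e-1)/2\rfloor$.
\end{enumerate}
\end{prop}

\begin{proof}
Part (1) is immediate from Lemma \ref{selfint}. For (2), attach to $v$ a total of $b$ vertices of genus $2$, each by two edges and each decorated with $\psi_1-\psi_2$. Use the remaining one or two edges for undecorated vertices of distinct positive genera. The inequality says exactly that this can be done in total genus $g$. All terms of the sum in Lemma \ref{selfint} are equal. They are nonzero because
\[
\int_{\Mb_{2,2}}\psi_1^3\psi_2(\psi_1-\psi_2)=\frac1{384}-\frac{29}{5760}\neq0.\qedhere
\]
\end{proof}

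\subsection{A bound on the degree}
By Eichler--Shimura theory, $W_lH^l(\M_{1,m})$ vanishes for $l>0$ unless $l$ is odd, $11\le l\le m$, and $l\neq13$. It is then a sum of Specht modules of shape $(m-l+1,1^{l-1})$, spanned by pullbacks of holomorphic and antiholomorphic $l$-forms on $\Mb_{1,l}$; see \cite{Getzler} and \cite[Section 2]{Ext}.

Let $\Omega_l(I)\subset H_l(\Mb_{1,I},\cc)$ be the part of Hodge types $(-l,0)$ and $(0,-l)$. Taking Specht generators, we see that it is spanned by classes that are alternating in some $l$-element subset $A\subset I$ and symmetric in $I\smallsetminus A$.

\begin{prop}\label{genusone}
Let $n\le10$, and let $k\le21$ be odd. If $k<33-2n$, then $B^1\cap H_k(\Mb_{g,n})=0$. If $k=33-2n$, this space is spanned by one copy of $H_{11}(\Mb_{1,11})$ for each partition of $g-1$ into $e=11-n$ distinct parts.
\end{prop}

\begin{proof}
The space is spanned by graphs in which $v$ has half-edges $I\sqcup S$ and class $\pi_S^*\eta$, where $\eta\in\Omega_l(I)$ and $\pi_S$ forgets $S$, and all other vertices are standard. Let $B(s)$ be the span of those with $|S|\le s$, and put $B(-1)=0$.

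Suppose we glue $\eta$, along half-edges in $I$, to the fundamental class of a vertex of genus at most one, and then pull back by $\pi_S$. We obtain a sum over the distributions of $S$ between the two vertices. After the rest of the graph is attached, all terms lie in $B(|S|-1)$ except the one with all of $S$ at $v$. In particular, modulo $B(|S|-1)$, we may contract an edge joining $I$ to a trivial vertex. This replaces $\eta$ by a class in $\Omega_l(I')$ with $|I'|=|I|+1$.

Thus $B(s)/B(s-1)$ is spanned by \emph{reduced} graphs: those with $|S|=s$, with no element of $I$ joined to a trivial vertex, and with $\eta$ alternating in $A$ and symmetric in $I\smallsetminus A$. Consider a reduced graph with nonzero class. We count the $l$ elements of $A$.
\begin{itemize}
\item At most $n$ are markings, and at most $s$ are joined to $S$.
\item At most $i_w$ are joined to a given vertex $w\ne v$. Indeed, if $g_w\le1$ there is at most one, because the fundamental class is symmetric. If $g_w\ge2$ there are at most $n_w<i_w$.
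\item At most one is joined to $I$. Otherwise, flipping a loop or exchanging two loops changes the sign of the class. If $l=11$, there is no loop inside $I$ at all, because $H_{11}(\Mb_{2,|I|-2})=0$ \cite{CLP} and gluing a loop commutes with $\pi_S^*$.
\end{itemize}
Since $k=l+2s+2\sum i_w$, we obtain $k\ge 3l-2n-2\ge43-2n$ if $l\ge15$, and $k\ge33-2n$ if $l=11$. This proves the first claim.

Now let $k=33-2n$. Then $l=11$ and the bounds are attained. So every marking lies in $A$, every element of $S$ is joined to $A$, and every nontrivial $w\neq v$ has type $(0,4)$ or $(1,1)$ and is joined to exactly one element of $A$.

\smallskip
\emph{Step 1: if $I\neq A$, the class lies in $B(s-1)$.} An element of $I\smallsetminus A$ must be joined to a vertex $w$ of type $(0,4)$. So there are two edges between $I$ and $w$. Gluing them sends $\eta\otimes[\Mb_{0,4}]$ to a class in $H_{13}(\Mb_{2,|I|})$, and it suffices to show that this class is zero.

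Pull back a generator from Theorem \ref{H13} to $\Mb_{1,I}\times\Mb_{0,4}$. The terms correspond to degenerations with a new edge that separates the curve into two parts of genus one. The new edge cannot come from $w$, since the side containing $v$ would have genus two. So every term is pulled back from $\Mb_{1,I}$, and pairs to zero with $\eta\otimes[\Mb_{0,4}]$.

\smallskip
\emph{Step 2: we may take $s=0$.} By Theorem \ref{H13} and Lemma \ref{selfint}, for $h\ge1$ we have
\begin{equation}\label{tail}
H_{13}(\Mb_{h+1,10})\cong H_{11}(\Mb_{1,11}),\qquad
\xi_*(\eta\otimes\gamma)\longmapsto \Big(\int_\gamma\psi\Big)\eta
\quad\text{for }\gamma\in H_2(\Mb_{h,1}).
\end{equation}
Suppose $I=A$ and $y\in S$. Gluing the loop through $y$ sends $\pi_y^*\eta$ to $H_{13}(\Mb_{2,10})$. By \eqref{tail}, the result is $\xi_*(\eta'\otimes[\Mb_{1,1}])$ for some $\eta'$. Pulling back along $S\smallsetminus y$ shows that our class lies in $B(s-1)$.

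So we need only consider graphs in which $v$ has valence $11$ and carries all the markings. Such a graph has class zero if $v$ is adjacent to a trivial vertex, because contracting leads to reduced graphs with $s=0$ and $|I|>11$.

\smallskip
\emph{Step 3: the class is zero if two edges at $v$ lead to the same component of $\Gamma\smallsetminus v$.} In that case two vertices of type $(0,4)$ are connected in $\Gamma\smallsetminus v$. We induct on the length of a shortest path between two such vertices. Let $x$ and $y$ be the half-edges by which its endpoints are attached to $v$.

On $\Mb_{0,5}$, with markings $x,a,b,c,d$, Keel's relations give
\begin{equation}\label{keel}
[xab\,|\,cd]\equiv[ab\,|\,cdx]
\end{equation}
modulo divisors on which $x$ lies on a trivial vertex. Those divisors contribute zero, by the end of Step 2. If the path has an interior vertex, \eqref{keel} shortens it. Otherwise, pull \eqref{keel} back along the map forgetting $y$. Terms with $x$ and $y$ on the same vertex contribute zero, because $\eta$ is alternating. What remains says that $[xab\,|\,cdy]$ and $[yab\,|\,cdx]$ give the same class. They also give opposite classes, so both are zero.

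\smallskip
We are left with stars whose outer vertices carry classes in $H_2(\Mb_{h_i,1})$, where $\sum h_i=g-1$. By \eqref{tail}, these may be replaced by fixed classes depending only on $h_i$. The result vanishes if two of the $h_i$ agree, since $\eta$ is alternating.
\end{proof}

\section{Restricting to curves of low gonality}\label{gonality}

In this section, we locate the low degree homology of $\M_g$. Let $G_d\subset\M_g$ be the closed locus of curves of gonality at most $d$, where $g\ge2$. Let $\LL$ be a local system of rational vector spaces on $\M_g$.

\begin{prop}\label{support}
The map $H_p^{\BM}(G_d,\LL)\to H_p^{\BM}(\M_g,\LL)$ is surjective for $p\le 2g+d-3$.
\end{prop}

For $d=1$, this is Harer's bound. The proof combines Arbarello's filtration by Weierstrass points \cite{Arbarello} with the factorization argument behind Bianchi's Koszul property for symmetric groups \cite{Bianchi}.

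\begin{proof}
Let $Q_e$ parametrize a curve $C$, a point $x\in C$, and a line in $H^0(C,\O(ex))/\cc$. It is proper over $\M_g$, contains $Q_{e-1}$ as a closed substack, and maps into $G_e$. For large $e$, it is a projective bundle over $\M_{g,1}$, so its homology surjects onto that of $\M_g$. It therefore suffices to prove
\begin{equation}\label{Qe}
H_p^{\BM}(Q_e\smallsetminus Q_{e-1},\LL)=0\quad\text{for }p<2g+e-3.
\end{equation}

Let $H$ parametrize triples $(C,x,f)$, where $f$ has a pole of order exactly $e$ at $x$ and no other pole, together with a labeling of the sheets of $f$ over $\operatorname{Im}z\ll0$. The map $f$ has $b=2g+e-1$ finite branch points, with multiplicity. The quotient $H/\ss_e$ is a torsor over $Q_e\smallsetminus Q_{e-1}$ under $\cc\rtimes\cc^*$, whose Borel--Moore homology begins in degree $3$. So \eqref{Qe} follows if $H_i^{\BM}(H,\LL)=0$ for $i\le b$.

The \emph{height} of a transposition is the larger of the two letters it moves. Each $\sigma\in\ss_e$ has a unique factorization into transpositions of strictly increasing heights, and its length $|\sigma|$ is minimal. Any other minimal factorization has a lexicographically larger sequence of heights. Indeed, if $t$ is followed by $t'$ of smaller or equal height, then rewriting $tt'$ as $t'(t'tt')$ or $(tt't)t$, respectively, lowers the sequence.

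Filter $H$ by the number $\rho\ge1$ of horizontal lines that contain branch points. Read off the local monodromies line by line, from left to right, using paths that ascend at the far left and then run just below the given line. Replace each monodromy by its increasing factorization. This gives a word of $b$ transpositions, distributed among $\rho$ lines.

For fixed $\rho$, the only specializations are collisions of neighboring branch points on a line. The monodromies multiply, and by Riemann--Hurwitz the limit lies in $H$ exactly when their lengths add. Such a collision either preserves the word or lowers its sequence of heights. Thus $H$ has a finite closed filtration whose successive differences are disjoint unions of loci with a fixed word and distribution.

Coordinates on such a locus are the imaginary parts $y_1<\dots<y_\rho$ and the real parts $x_1,\dots,x_b$. Consecutive letters on a line satisfy $x_i\le x_{i+1}$ if the height increases, and $x_i<x_{i+1}$ otherwise. The locus is therefore homeomorphic to $\rr^a\times[0,\infty)^{b+\rho-a}$ for some $a$. Its Borel--Moore homology, with any local coefficients, vanishes outside degree $b+\rho>b$.
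\end{proof}

We also need a well-known fact in odd genus.

\begin{lem}\label{affine}
If $g$ is odd and $d=(g+1)/2$, then $H_p^{\BM}(G_d,\LL)\to H_p^{\BM}(\M_g,\LL)$ is surjective for $p<3g-3$.
\end{lem}

\begin{proof}
The closure of $G_d$ supports a divisor with class a positive multiple of $(g+3)\lambda-\frac{g+1}6\delta_0-\sum i(g-i)\delta_i$ \cite{HM}. Adding positive multiples of all boundary divisors gives a multiple of the ample class $12\lambda-\delta$ \cite{CH}. So $\M_g\smallsetminus G_d$ has affine coarse space, and Artin vanishing applies.
\end{proof}

\section{The base cases}\label{base}

In this section, we list the local systems that can give odd vertices of genus at least two and degree at most $21$.

\subsection{Projective models}
A stack $T$ over $\M_g$ is \emph{$m$-even} if $T\times_{\M_g}\M_{g,j}$ is even for all $j\le m$. This can be checked on a stratification, or on a proper cover.

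We use the method of \cite{CL}. The quotient of a smooth even variety by a linear algebraic group is even. So are vector bundles, Grassmann bundles, and open substacks over an even stack. Suppose $T=[U/G]$, where $U$ is an open set of sections of a vector bundle on a smooth projective even variety $Y$, and the curves are their zero loci. Projecting to $[Y^j/G]$ shows that $T$ is $m$-even in either of two cases:
\begin{enumerate}
\item[(I)] any $m$ distinct points on any of the curves impose independent conditions;
\item[(II)] $G$ has finitely many orbits on $Y^m$.
\end{enumerate}
For a smooth curve $C$ on a rational surface $Y$, condition (I) holds when $m<-K_Y\cdot C$. Indeed, $H^1(\O_Y)=0$, and $\O_C(C)$ twisted down by the points has degree greater than $2g-2$.

\begin{lem}\label{even}
\begin{enumerate}
\item $G_2$ is $(2g+5)$-even, and is $14$-even when $g=4$.
\item $G_3$ is $(g+7)$-even for $g\ge4$.
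\item $G_4$ is $2$-even for $g\ge5$, and is $7$-even when $g=7$.
\item For $g=3,4,5,6,7,8,9$, the stack $\M_g$ is $m$-even with $m=11,11,9,9,4,5,1$, respectively.
\end{enumerate}
\end{lem}

\begin{proof}
For the presentations of the Hurwitz and Mukai strata as quotient stacks, see \cite{CE,Casnati,CL789}.

\smallskip
\emph{Hyperelliptic and trigonal curves.} These lie on Hirzebruch surfaces, with $-K_Y\cdot C$ equal to $2g+6$ and $g+8$, respectively. This gives (2), the first part of (1), and (4) for $g=4$.

Now take a divisor $Z$ of $14$ distinct points on a hyperelliptic curve of genus $4$. The locus where two points are conjugate is covered by spaces with $13$ markings, so we may remove it. The points are dependent only when $Z\sim 7g^1_2$. Then $Z$ is cut out by an equation $a_2(x)y=b_7(x)$, with $a_2$ and $b_7$ coprime, which defines a smooth rational curve on $Y$. We parametrize this locus by choosing that rational curve, $13$ points on it, and $C$ through those points. The last point is residual. The $13$ conditions are independent, so the locus is even.

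\smallskip
\emph{Plane models.} Consider pairs $(C,g^2_d)$ for which the series is base point free and maps $C$ birationally onto a plane curve with only double points. Let $\delta$ be the number of these, including infinitely near ones. An order in which to blow them up is a complete flag in the adjoint scheme, which is curvilinear of length $\delta$, so choosing one gives a finite cover. Modulo $\mathrm{PGL}_3$, this cover parametrizes a $\delta$-fold blowup $Y$ of $\pp^2$ and a smooth irreducible member of $|dL-2\sum E_i|$. The blowups, with $m$ points on them, are parametrized by a tower of smooth families of rational surfaces, which has no odd cohomology. So the cover is $m$-even for $m<3d-2\delta$. We obtain the following values, and in particular (4) for $g=3$.
\[
\begin{array}{c|ccccccc}
(g,d)&(3,4)&(6,5)&(6,6)&(7,6)&(8,6)&(7,7)&(8,7)\\\hline
m&11&14&9&11&13&4&6
\end{array}
\]

\emph{Bielliptic curves, $g\ge6$.} These have equations $y^2+by+c=0$ in the total space of a line bundle $L$ of degree $g-1$ on a genus one curve $E$. Up to nine distinct points impose independent conditions: they lie in at most nine fibers, which $c$ separates, and at most four fibers contain two points, which $b$ separates. The stack of pairs $(E,L)$ with $m\le9$ points on $E$ is even, because $\mathrm{SL}_2(\mathbb Z)$ has no cusp forms of weight below $12$. So the bielliptic locus is $9$-even.

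\smallskip
\emph{Tetragonal curves.} Fix the splitting types of the bundles $E$ and $F=\O(f_1)\oplus\O(f_2)$ of \cite{CE}, where $f_1\le f_2$ and $f_1+f_2=g+3$. The curves are zero loci of sections of $F^\vee(2)$ on the $\pp^2$-bundle $\pp E$ over $\pp^1$.

Condition (II) holds for $m=2$. For two points in one fiber, a Borel subgroup of $\mathrm{GL}_3$ has finitely many orbits on $\pp^2\times\pp^2$. For points in different fibers, the unipotent radical of $\Aut E$ acts independently on the two fibers, and the Levi factor has finitely many orbits on pairs of leading terms. This proves the first part of (3).

If $g=7$ or $8$, and $C$ has gonality four and no $g^2_6$, then $f_1=5$ \cite[Section 6]{Schreyer}. In this case $H^1(\operatorname{End}F)=0$, so every section of the normal bundle comes from $\pp E$. Its summands have degrees $4f_1$ and $4f_2$, so (I) holds for $m\le 21-2g$.

\smallskip
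\emph{Genus $6$ and $7$.} Let $g\ge6$. If $C\notin G_3$ is neither bielliptic nor a plane quintic, then any $g^2_6$ on $C$ is a plane model as above. If $g=7$ or $8$ and $C\notin G_4$, the same holds for any $g^2_7$. Every curve of genus $6$ has a $g^2_6$, and every curve of genus $7$ has a $g^2_7$. This proves the rest of (3), and (4) for $g=6,7$. It also shows that the locus of genus $8$ curves with a $g^2_7$ is $5$-even.

\smallskip
\emph{Genus $5$.} Outside $G_3$, the canonical curve is an intersection of three quadrics. By Riemann--Roch, up to nine points impose independent conditions on quadrics unless eight of them form a hyperplane section. These eight are then uniquely determined. We parametrize this locus by the hyperplane, seven points in it, the ninth point if there is one, and a net of quadrics through the chosen points. These conditions are independent, so the locus is even.

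\smallskip
\emph{Genus $8$.} A curve with no $g^2_7$ is a transverse linear section of $G(2,6)$, embedded by a rank two bundle $E$ with $\det E=K_C$ and $h^0(E)=6$ \cite{Mukai8}. A set $Z$ of at most five points is linearly independent unless it moves in a $g^1_5$, say $\xi$. In that case, the pencil trick and Riemann--Roch give
\[
12\le h^0(E\otimes\xi^{-1})+h^0(E\otimes\xi)=2h^0(E\otimes\xi^{-1})+10.
\]
So a section of $E$ vanishes on $Z$, and $Z$ lies in some $G(2,5)$. Since $C$ has no $g^2_6$, the $\pp^3$ spanned by $Z$ meets $G(2,5)$ exactly in the reduced scheme $Z$. Transverse sections of $G(2,5)$ by a $\pp^3$ form one $\mathrm{GL}_5$-orbit \cite{WY}. Hence the dependent configurations form finitely many $\mathrm{GL}_6$-orbits, and we conclude as in (II).

\smallskip
\emph{Genus $9$.} A curve outside $G_5$ is a linear section of the homogeneous variety $LG(3,6)$ \cite{Mukai9}, so (II) holds for $m=1$. A curve of gonality five is the rank two locus in $\pp E$ of a section of $\wedge^2F$ twisted by a line bundle, where $E$ and $F$ have ranks $4$ and $5$ on $\pp^1$ \cite{Casnati}. A point on the curve determines a point of $\pp E\times_{\pp^1}G(2,F)$, by recording the image of the skew form, and this imposes linear conditions on the section. For fixed splitting types, there are finitely many orbits of such points, namely products of Schubert varieties in the fibers with their smaller orbits removed. So each stratum is $1$-even.
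\end{proof}

\subsection{Local systems}
Let $\C_h^m$ be the $m$th fiber power of the universal curve over $\M_h$, for $h\ge2$. Write $X$ for a curve of genus $h$, and put $V=H_1(X)$. Let $P_p(h,\lambda)$ be the lowest weight part of $H_p^{\BM}(\M_h,V_\lambda)$, where $V_\lambda$ is the symplectic local system of highest weight $\lambda$. There is an $\ss_m$-equivariant decomposition
\begin{equation}\label{leray}
P_u(\C_h^m)=\bigoplus_{p,\lambda}P_p(h,\lambda)\otimes\Hom_{\mathrm{Sp}}\big(V_\lambda,H_{u-p}(X^m)\big),
\end{equation}
induced by algebraic correspondences \cite{PTY}, which splits the Leray filtration. Because $V$ has odd degree, $\Hom_{\mathrm{Sp}}(V_\lambda,V^{\otimes|\lambda|})$ is the Specht module of the transpose of $\lambda$.

We call $P_p(h,\lambda)$ \emph{extreme} if every simple constituent of the dual $\ell$-adic Galois representation has a Hodge--Tate weight $0$. A nonzero extreme representation cannot be a subquotient of the positive degree homology of a rational $\Mb_{g,n}$. We will use that $\Mb_{g,n}$ is rational for $g=2,3,4,5$ and $n\le12,14,15,12$, respectively \cite{CF}.

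\begin{prop}\label{list}
Fix a sufficiently large $\ell$. Suppose $h\ge2$ and $P_p(h,\lambda)\neq0$, with $w=p+|\lambda|$ odd and at most $21$. Then $p\ge 2h-1$, $|\lambda|\ge12$, and one of the following holds:
\begin{enumerate}
\item[(i)] $h\le3$ and $\lambda_1-\lambda_2\ge10$;
\item[(ii)] $P_p(h,\lambda)$ is extreme, and either $h=2$ and $14\le|\lambda|\le18$, or $h=3$ and $\lambda=(8,8)$;
\item[(iii)] $h=3$, $\lambda=(8,4,4)$, and $w=21$;
\item[(iv)] $h=4$, $|\lambda|=12$, $\lambda_1\ge10$, and $w=21$;
\item[(v)] $h=3$, $|\lambda|=13$, and $w=19$ or $21$;
\item[(vi)] $(h,|\lambda|)=(3,15)$ or $(4,13)$, and $w=21$.
\end{enumerate}
Moreover, $p=3$ if $h=2$.
\end{prop}

\begin{proof}
Put $m=|\lambda|$. The group $P_p(h,\lambda)$ vanishes if it is supported on an $m$-even locus. By Proposition \ref{support}, we have $p\ge2h-1$, and the group is supported on $G_{p-2h+3}$.

\smallskip
\emph{Genus at least $5$.} If $p=2h-1$, then $m\le22-2h$, and Lemma \ref{even}(1) applies. Otherwise $m\le21-2h$, so $h\le10$, and we use the other parts of Lemma \ref{even}.
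\begin{itemize}
\item For $h=10$, the support is $G_4$ and $m\le1$.
\item For $h=9$, either $m\le1$, or $m=2$ and the support is $G_4$, or $m=3$ and the support is $G_3$.
\item For $h=8$ we have $m\le5$, and for $h=6$ we have $m\le9$.
\item For $h=7$, either $m\le3$, or $m\le7$ and $p<18$. In the second case the support is $G_4$, by Lemma \ref{affine}.
\item For $h=5$, either $m\le9$, or $m\le11$ and $p<12$. In the second case the support is $G_3$, by Lemma \ref{affine}.
\end{itemize}

\emph{Genus $4$.} Lemma \ref{even} excludes $m\le11$ and $p=7$, leaving $(p,m)=(8,13)$ and $(9,12)$. In the latter case, we must show that every $\ss_{12}$-constituent of the odd part of $P_*(\C_4^{12})$ has at least ten rows. The diagonals and the hyperelliptic locus are even. So is the locus where the twelve points impose independent conditions on the surface $Q$, the quadric containing the canonical curve.

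On the remaining locus, the points form a divisor $Z\in|2K_C|$. Then $Z=C\cap E$ for a unique quadric section $E$ of $Q$. The curve $E$ is reduced, and $Z\in|\O_E(3)|$ lies in its smooth locus. Given $(E,Z)$, the choices of $Q$ and $C$ form an open subset of a tower of projective bundles.

The singular curves $E$ fall into finitely many projective equivalence classes, by the classification of pencils of quadrics. Their components are rational, and eleven of the points determine the twelfth. So the ordered divisors $Z$ form open subsets of products of rational curves, and these strata are even.

For smooth $E$, the pairs $(E,Z)$ have the cohomology of the kernel of the sum map $E^{12}\to E$, taken over $\M_{1,1}$. Odd pure classes arise only from summands $\Sym^aH^1(E)$ of $H^*(E^{12})$ with $a\ge10$. A highest weight vector of such a summand is a sum of tensors that repeat one odd class at least ten times. So the corresponding representations of $\ss_{12}$ have at least ten rows.

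\smallskip
\emph{Genus $2$.} Only even $m$ occur. The dual of $P_p(2,\lambda)$ embeds in the top weight part of $H^p_c(\A_2,V_\lambda)$. Write $\lambda=(a,b)$. By \cite[Theorem 2.1]{Petersen}, this part vanishes for odd $p\neq3$. For $p=3$, its constituents are of three kinds:
\begin{itemize}
\item the four-dimensional representations of Siegel eigenforms that are not lifts;
\item the representations of elliptic eigenforms of weight $a+b+4$;
\item Tate twists of those of weight $a-b+2$, which occur only if there are also cusp forms of weight $a+b+4$.
\end{itemize}
The first kind is irreducible for large $\ell$ \cite{Ramakrishnan}, and the first two kinds have a Hodge--Tate weight $0$. The third requires $a-b\ge10$ and $m\ge12$, which is case (i). Outside that case the group is extreme, so it vanishes for $m\le12$ by rationality.

\smallskip
\emph{Genus $3$.} We have $12\le m\le16$. Odd $m$ gives (v) and (vi). For even $m$, the Torelli map embeds the dual of $P_p(3,\lambda)$ in the intersection cohomology $IH^p(\A_3^{\mathrm{Sat}},V_\lambda)$. By \cite{Taibi}, the latter is a sum over the level one Arthur parameters with infinitesimal character $(\lambda_1+3,\lambda_2+2,\lambda_3+1)$. Each contributes a tensor product of spin representations, and tempered parameters contribute only in degree $6$.

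For $\lambda\ne0$, the other parameters have three shapes \cite{CR}. Here $f$ and $f'$ are elliptic eigenforms of motivic weights $a,a'\ge11$.
\begin{itemize}
\item $(f\otimes f')\oplus[3]$, with $a>a'$. The infinitesimal character is $(\frac{a+a'}2,\frac{a-a'}2,1)$, so $\lambda_1-\lambda_2=a'-1\ge10$.
\item $\Sym^2f\oplus f'[2]$. Here $m+6=a+a'$, which forces $a=a'=11$ and $\lambda=(8,4,4)$.
\item $f[2]\oplus[3]$. Here $\lambda=(c,c)$ with $a=2c+5$. The contribution either lies in even degrees, or consists of the representation of $f$ in degree $5$ and its Tate twist in degree $7$.
\end{itemize}
In the last case, $P_5(3,\lambda)$ is extreme, and $P_7(3,\lambda)$ is the pure part of $H^5(\M_3,V_\lambda)$, which is a quotient of $IH^5$. Both vanish for $c\le7$, because $\Mb_{3,2c}$ is rational. Only $c=8$ and $p=5$ remains.
\end{proof}

\section{Eliminating odd vertices of higher genus}\label{higher}

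In this section, we show that all classes in the range of Theorem \ref{extremal} come from genus one.

\subsection{Two small cases}
For $h\ge2$ and odd $j\le13$, we have $W_jH^j(\M_{h,m})=0$, by \cite{BFP,CLP} and Theorem \ref{H13}. We also use the vanishing $W_{15}H^{15}(\M_{3,m})=0$, which is part of the computation of $H^{15}$ in \cite{BIKL}.

\begin{lem}\label{small}
We have $H_{19}(\Mb_{5,9})\subset B^2$ and $H^{21}(\Mb_{6,7})=0$.
\end{lem}

\begin{proof}
The group $H^k(\Mb_{g,n})$ is spanned by graphs with $e$ edges whose vertices carry lifts of pure cohomology classes of total degree $k-2e$. In both cases, a vertex of type $(h,m)$ satisfies $2h-2+m\le17$ and $m\le n+2e$. By Lemma \ref{even}(4) and Proposition \ref{list}, an odd vertex with $h\ge2$ has $h\le3$ and $m\ge12$.

For $H^{19}(\Mb_{5,9})$, this forces $e\ge2$, so the vertex has degree at most $15$ and cannot have genus $3$. Thus $H^{19}\subset B^2$. Hard Lefschetz gives the same for $H^{23}=H_{19}$.

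For $H^{21}(\Mb_{6,7})$, an odd vertex with $h\ge2$ requires $e\ge3$. So $e=3$, $h=2$, and the degree is $15$. The class then comes from $H^3(\M_2,V_\lambda)$ with $|\lambda|=12$, and $\lambda_1\ge11$ by Proposition \ref{list}. Such classes are spanned by classes that are alternating in $11$ half-edges. Likewise, in genus one and degree $l$, we may take the class to be alternating in $l$ half-edges.

Call the alternating set $A$. No edge has both ends in $A$, so $|A|\le7+e$. This excludes $h=2$. In genus one, $l+2e\le21$ now gives $l=11$ and $e=4$ or $5$. By Theorem \ref{H13}, we can trade each loop at $v$ for an edge to a new vertex. So at least four edges lead from $A$ to other vertices.

An undecorated vertex meets at most one of these edges. Call a neighbor a \emph{tail} if it is undecorated, of valence one, and joined to $A$. Tails have distinct positive genera, so three tails would give $g\ge7$.

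If $e=4$, all markings lie at $v$, and one neighbor carries a pure class of degree $2$. That neighbor has genus at least $2$. Its class is a combination of $\kappa_1$ and $\psi$ classes, so it meets at most two edges. With one edge there are three tails. With two edges there are two tails, and $g\ge1+1+2+(1+2)=7$.

If $e=5$, there are no other decorations. If all five edges start in $A$, at most one marking lies off $v$, and there are four tails. Otherwise all markings lie at $v$. To avoid three tails, the fifth edge must join two neighbors of $v$, both of positive genus. Again $g\ge1+1+(1+1)+(1+2)=7$. So every generator vanishes.
\end{proof}

\subsection{The induction}

\begin{prop}\label{reduction}
If $n\le10$ and $k\le\min(21,33-2n)$ is odd, then $H_k(\Mb_{g,n})\subset B^1$.
\end{prop}

\begin{proof}
We induct on $k$. When $k=21$, we may use that
\begin{equation}\label{85}
H^{21}(\Mb_{8,5})=0.
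\end{equation}
Indeed, $\M_{8,5}$ is even, so this group is spanned by Gysin images of classes of degree $19$ on boundary divisors. The spaces $\Mb_{7,7}$ and $\Mb_{h,m}$ with $m\le6$ have no odd cohomology in degrees up to $19$, by induction and Proposition \ref{genusone}.

\smallskip
\emph{Step 1: a filtration.} Let $h\ge2$. Restricting to curves with rational tails and pushing forward gives a surjection
\[
c\colon H_u(\Mb_{h,m})\to P_u(\C_h^m).
\]
Its kernel is spanned by graphs whose vertices have genus less than $h$, or genus $h$ and degree less than $u$.

To see this, note first that the complement of the rational tails locus contributes only smaller genera. The rational tails locus itself is obtained from $\C_h^m$ by blowing up the diagonals \cite{FM}. By the blowup formula, the kernel of pushforward is spanned by classes on the exceptional divisors, indexed by $T\subset\{1,\dots,m\}$, of the form $\zeta^a\cap(z\otimes[\Mb_{0,|T|+1}])$. Here $\zeta$ is a divisor class and $a\le|T|-3$. These have positive degree on the rational factor, and hence smaller degree on the other factor.

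Filter $H_k(\Mb_{g,n})$ lexicographically by triples $(h,u,p)$. Here the odd vertex $v$ has genus $h$ and degree $u$, and $c(\gamma_v)$ lies in the sum of the terms of \eqref{leray} with base degree at most $p$. We show that the graded pieces with $h\ge2$ vanish.

Fix $(h,u,p)$. Contracting an edge from $v$ to a trivial vertex pushes $c(\gamma_v)$ forward along a diagonal. This preserves the filtration, and acts on the graded piece by the diagonal map on $H_*(X^m)$. So we may assume that the other vertices are standard and that no neighbor of $v$ is trivial.

Fix such a graph, a partition $\lambda$, and $z\in P_p(h,\lambda)$. For $\tau\in\Hom_{\mathrm{Sp}}(V_\lambda,H_{u-p}(X^m))$, let $\phi(\tau)$ be the element of the graded piece given by $z\otimes\tau$. By Weyl's invariant theory, it suffices to consider $\tau$ of the following form. A set of $|\lambda|$ \emph{active} half-edges carries an element $\tau_0\in\Hom_{\mathrm{Sp}}(V_\lambda,V^{\otimes|\lambda|})$. Each other half-edge is labeled $\pt$ or $[X]$, or belongs to a pair labeled by the diagonal $[\Delta]$.

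Suppose $\phi(\tau)\neq0$. Then $w=p+|\lambda|$ is odd and at most $k$, so Proposition \ref{list} applies. In particular, $\lambda_1\ge2$.

\smallskip
\emph{Step 2: $\phi$ vanishes if a loop has one end labeled $\pt$ and the other end active or labeled $\pt$.} Let $a,b$ be the ends of the loop, and let $x$ be another half-edge at $v$. Consider the graph in which $x$ has been moved to a trivial vertex inserted in the loop. Contracting either of its two new edges returns the original graph. We compare the results using $\Delta_*\alpha=\alpha\otimes\pt+\pt\otimes\alpha$ for $\alpha\in V$.

First make one of the two edges active at $v$, and label the other $\pt$. The comparison shows that $\phi$ vanishes when $x$ is active and both $a$ and $b$ are labeled $\pt$.

Next make both edges active. The terms with $\pt$ at $x$ cancel. After flipping the loop, we find that, when $a$ is labeled $\pt$ and $b$ is active, $\phi$ is unchanged by transposing $b$ with any other active half-edge $x$. So $\phi$ factors through the $\ss_{|\lambda|}$-coinvariants of the Specht module. These vanish because $\lambda_1\ge2$.

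\smallskip
\emph{Step 3: counting.} Put $t=(k-w)/2$. By a \emph{block}, we mean a half-edge labeled $[X]$, a pair labeled $[\Delta]$, a nontrivial vertex of genus at most one, or a half-edge at a vertex of genus at least two other than $v$. By Lemma \ref{standard}, there are at most $t$ blocks.

By Step 2, each active half-edge is a marking, is joined to a block, or lies on one of $r$ loops with both ends active. The map $\tau_0\mapsto\phi(\tau)$ is invariant under the group $\ss_2\wr\ss_r$ of these loops, and under permutations of the active half-edges joined to any one block. By the Littlewood and Pieri rules, $\lambda$ is obtained from a partition $\nu$ of $2r$ with columns of even length by adding at most $n$ boxes and at most $t$ vertical strips. Hence
\begin{equation}\label{count}
|\lambda|\le2r+n+ht,\qquad r\le|\lambda|-\lambda_1.
\end{equation}
If $h\le3$, then $\nu=(r,r)$, so also
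\begin{equation}\label{count2}
r\le\lambda_2,\qquad\lambda_1-\lambda_2\le n+t.
\end{equation}

\smallskip
\emph{Step 4: gluing loops.} Choose $\tilde z\in H_w(\Mb_{h,|\lambda|})$ that restricts on the rational tails locus to the pullback of $z\otimes\tau_0$. It is unique modulo $B^{h-1}$. Let $\iota$ glue $r_0\le r$ of the active loops. We claim that
\begin{equation}\label{criterion}
\iota_*\tilde z\in B^{h-1}\quad\Longrightarrow\quad\phi(\tau)=0.
\end{equation}

Add the inactive half-edges to $\iota_*\tilde z$ one at a time, using the universal curve $\pi$ of the glued space. For a label $[X]$, apply $\pi^*$. For a pair $[\Delta]$, apply $\pi^*$ and attach a trivial vertex at the new point. For a label $\pt$, apply $c_1(\omega_\pi)\cap\pi^*$. These operations preserve $B^{h-1}$, so the result is a class $\iota_*z'\in B^{h-1}$ with $z'\in H_u(\Mb_{h,m})$.

Let $y$ be the new point. By the projection formula, the last operation acts on the image under $c$ by pullback followed by multiplication with $K_y+\sum_j\Delta_{yj}$. Here $j$ runs over the ends of the glued loops. On the fiber $X^m$, this gives $2h-2+2r_0$ times the desired label $\pt$, plus terms in which an end of a glued loop is labeled $\pt$. Later operations keep those terms in the form treated in Step 2.

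So the graph decorated with $z'$ represents a nonzero multiple of $\phi(\tau)$ in the graded piece. It also lies in $B^{h-1}$, which proves \eqref{criterion}.

\smallskip
\emph{Step 5: the six cases.} From $k\le21$ and $2n\le33-k$, we obtain
\[
n+t\le\frac{33-w}2,\qquad n+2t\le27-w,\qquad n+3t\le\frac{75-3w}2.
\]
If $w=21$, then $t=0$ and $n\le6$. We go through Proposition \ref{list}.

In case (i), $w\ge15$, so $n+t\le9$. This contradicts \eqref{count2}.

In case (ii), \eqref{count} gives $r\ge2$. Gluing two loops lands in $\Mb_{4,|\lambda|-4}$ or $\Mb_{5,12}$, which is rational. The map $z\mapsto\iota_*\tilde z$ modulo $B^{h-1}$ is Galois equivariant and has extreme source, so it is zero. Apply \eqref{criterion}.

In case (iii), \eqref{count2} gives $r\le4$, and in case (iv), \eqref{count} gives $r\le2$. Both contradict $|\lambda|\le2r+6$.

In case (v) with $w=19$, we have $r\ge2$, and gluing two loops lands in $H_{19}(\Mb_{5,9})\subset B^2$. With $w=21$, we have $r\ge4$, and gluing three loops lands in $H_{21}(\Mb_{6,7})=0$. Apply Lemma \ref{small} and \eqref{criterion}.

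In case (vi), we have $r\ge5$ for $h=3$ and $r\ge4$ for $h=4$. Gluing this many loops lands in $H_{21}(\Mb_{8,5})$, which vanishes by \eqref{85}.

Thus $\phi(\tau)=0$ in every case.
\end{proof}

\section{Proofs of the main results}\label{proofs}

\begin{proof}[Proof of Theorem \ref{extremal}]
Propositions \ref{genusone} and \ref{reduction} give (1), and bound the dimension in (2) from above. The classes of Proposition \ref{nonvanishing}(1) attain this bound. They transform by the sign character, since all markings lie on the central vertex.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By hard Lefschetz, the odd degrees with nonzero cohomology form an interval symmetric about $3g-3+n$. So it suffices to find the lowest one. There is none for $g=0$.

For $n\ge11$, the lowest degree is $11$ when $g=1$. When $g\ge2$ it is $13$, by \cite{CLP} and pullback from $n=10$.

For $6\le n\le10$, Theorem \ref{extremal} shows that the lowest degree is at least $33-2n$, with equality exactly when $g\ge1+\binom{12-n}2$. For $n=10,9,8,7,6$, these bounds on $g$ are $2,4,7,11,16$. Proposition \ref{nonvanishing}(2) supplies classes of degree $19$ for $n=8$ and $g\ge5$, and of degree $21$ for $n=7$ and $g\ge7$.

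This leaves the pairs with $7\le n\le10$ and $\mu(g,n)=\infty$. All of them have $3g-3+n\le33-2n$, except $(6,7)$, so they have no odd cohomology. The space $\Mb_{6,7}$ has dimension $22$, and it has no odd cohomology by Lemma \ref{small}.

Finally, for $n\le6$ and $\mu(g,n)=\infty$, Theorem \ref{extremal} gives vanishing for all odd $k\le21$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{anyodd}]
For $n\le10$, the first statement is Proposition \ref{nonvanishing}(2). For $n\ge7$, the table shows that $\mu(g,n)$ is finite exactly when $g\ge1$ and $2g+3n\ge34$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{largeg}]
For $g\ge36$, degree $23$ is in the stable range $3k\le2g-2$ \cite{RW}, where the cohomology of $\M_{g,n}$ is generated by $\kappa$ and $\psi$ classes \cite{MW,Looijenga2}. So $H^{23}(\Mb_{g,n})$ is spanned by Gysin images of classes of degree $21$ on boundary divisors.

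Let $n\le4$. Both factors of a separating divisor have at most five markings, so these divisors contribute nothing, by Theorem \ref{extremal}(1). The nonseparating divisor contributes the $\ss_2$-invariants of $H^{21}(\Mb_{g-1,n+2})$. This group is zero for $n\le3$, and is a sum of sign representations for $n=4$. Hence $H^{23}(\Mb_{g,n})=0$. The second statement now follows from Theorem \ref{extremal} and Proposition \ref{nonvanishing}(1).
\end{proof}

\end{document}
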